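\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb}

\newcommand{\F}{\mathcal{F}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ah}{\widehat{A}}
\newcommand{\gen}[1]{\langle #1\rangle}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\newcommand{\Spin}{\textup{Spin}}
\newcommand{\Sol}{\textup{Sol}}
\renewcommand{\labelenumi}{\textup{(\alph{enumi})}}

\newtheorem{Th}{Theorem}
\newtheorem{Co}[Th]{Corollary}
\renewcommand{\theTh}{\Alph{Th}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}

\title{Simple 2-fusion systems with abelian subgroups of large exponent}
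\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a simple saturated fusion system over a finite $2$-group which has a weakly closed abelian subgroup of exponent at least $2^{16}$ is either the fusion system of a simple group of Lie type in odd characteristic or a Benson--Solomon system. No restriction is placed on the rank or on the components of centralizers. The same conclusion follows from a condition on the $2$-group alone. As consequences, we get an absolute bound for the exponent of the center of the $2$-group in all other simple systems, and we verify Solomon's conjecture over the Sylow $2$-subgroups of all simple groups of Lie type over $\mathbb{F}_q$ when $q$ is $2$-adically close to $\pm1$.
\end{abstract}

\maketitle

A saturated fusion system over a finite $2$-group $S$ is a category of injections between subgroups of $S$, modelled on the category $\F_S(G)$ defined by conjugation in a finite group $G$ with Sylow $2$-subgroup $S$. It is \emph{exotic} if it is not of the form $\F_S(G)$. The only known exotic simple systems at the prime $2$ are the Benson--Solomon systems $\F_\Sol(q)$ of \cite{LO}, and Solomon has conjectured that there are no others.

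Broto, M\o ller and Oliver \cite{BMO} proved that the $2$-fusion system of a group of Lie type over $\mathbb{F}_q$, for odd $q$, depends only on the type and on the closure of $\gen{q}$ in $\Z_2^\times$. So the systems of each type form a tower, indexed by the exponent of the $2$-part of a maximal torus. The Benson--Solomon systems form one more such tower. Our aim is to prove a converse: a ``torus'' of large exponent forces a simple fusion system to lie in one of these towers.

\begin{Th}\label{ThA}
Let $\F$ be a simple saturated fusion system over a finite $2$-group $S$. Assume either
\begin{enumerate}
\item some abelian subgroup of $S$ of exponent at least $2^{16}$ is weakly closed in $\F$; or
\item $S$ has a normal abelian subgroup $D$ of exponent at least $2^{17}$ such that each $g\in S$ with $[D,g,g]=1$ centralizes $D$.
\end{enumerate}
Then $\F$ is isomorphic to the $2$-fusion system of a finite simple group of Lie type in odd characteristic, or to $\F_\Sol(q)$ for some odd $q$.
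\end{Th}

Here a subgroup is \emph{weakly closed} if it is its only $\F$-conjugate. Condition (b) does not involve $\F$, and it has the following special cases.

\begin{Co}\label{CoB}
Let $\F$ be a simple saturated fusion system over a finite $2$-group $S$.
\begin{enumerate}
\item If $Z(S)$ has exponent at least $2^{17}$, then $\F$ is the fusion system of a simple group of Lie type in odd characteristic.
\item If $S$ is a Sylow $2$-subgroup of a simple group of Lie type over $\mathbb{F}_q$, of any type and rank, and $2^{19}\mid q^2-1$, then the conclusion of Theorem \ref{ThA} holds.
\end{enumerate}
\end{Co}

Some bound on the exponent is needed, since the fusion system of the O'Nan group has a weakly closed subgroup $(\Z/4)^3$. We expect that exponent $8$ suffices in Theorem \ref{ThA}(a), but have not proved this. The point is that the constants are absolute. The abelian subgroup need not be homocyclic or self-centralizing, and its rank can be arbitrarily large compared to its exponent.

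Solomon's conjecture is known for $2$-groups of sectional rank at most $4$ \cite{O} and for those of order at most $2^{10}$ \cite{AOV,X}. Aschbacher's version of Walter's theorem \cite{A3} has a conclusion like ours. It starts from an involution centralizer with a component of Lie type, and assumes that the components of all involution centralizers are known. Corollary \ref{CoB}(a) should be compared with a theorem of Goldschmidt, extended to fusion systems by Lynd and Park \cite{LP}, which bounds the exponent of $Z(S)$ in terms of the nilpotence class of $S$.

The proof attaches ``roots'' to the abelian subgroup, much as Dwyer and Wilkerson \cite{DW} do for the maximal torus of a $2$-compact group. We show that roots of large order exist, and then that one of three things happens: $S$ is dihedral; or some root gives a quaternion fusion packet, so that Aschbacher's classification \cite{A2} applies; or three roots generate the Weyl group of the $2$-compact group $DI(4)$, which leads to $\F_\Sol(q)$. The theorem of \cite{A2} is by far the deepest result we quote, and we do not invoke the classification of finite simple groups. The local arguments are in the tradition of \cite{Go,Ha,HT}, and Proposition \ref{p:GS} adapts an argument of Glauberman and Solomon \cite{GS}.

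Section 1 collects general facts about fusion systems. Tori and roots are defined in Section 2, where we prove that roots exist. Roots of dihedral and of quaternion type are studied in Sections 3 and 4. The Benson--Solomon systems are identified in Section 5, and the two results above are proved in Section 6.

\section{Fusion systems}

Throughout, $\F$ is a saturated fusion system over a finite $2$-group $S$. ``Conjugate'' means $\F$-conjugate, a \emph{morphism on} $P$ is an element of $\Hom_\F(P,S)$, and $c_g$ is conjugation by $g$. We refer to \cite{AKO} for the Sylow and extension axioms, Alperin's fusion theorem, and the saturation of normalizers, centralizers and central quotients. We also use the following results.
\begin{itemize}
\item[(F1)] Let $\E$ be a saturated subsystem over a strongly closed subgroup $T$. Assume $\psi\varphi\psi^{-1}$ lies in $\E$ whenever $P\le Q\le T$, $\varphi\in\Hom_\E(P,Q)$ and $\psi\in\Hom_\F(Q,T)$. Then $O^{2'}(\E)$ is normal in $\F$ \cite{Cr}.
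\item[(F2)] If $T$ is strongly closed, each morphism on $P$ agrees modulo $T$ with a morphism on $PT$ \cite[\S II.5]{AKO}.
\item[(F3)] The layer $E(\F)$ is normal in $\F$ and is the central product of the components. If $U$ is fully normalized, the components of $C_\F(U)$ are contained in $E(\F)$ \cite{A1}.
\item[(F4)] Let $\Delta$ be a set of centric subgroups, closed under conjugacy and overgroups, which contains the centric radical ones. The partial normal subgroups $\mathcal{N}$ of the linking locality with object set $\Delta$ correspond bijectively to the normal subsystems of $\F$, and $\mathcal{N}$ gives a subsystem over $\mathcal{N}\cap S$ \cite[Theorem A]{CH}.
\end{itemize}

A \emph{quaternion fusion packet} in $\F$ is a nonempty $\F$-invariant set $\Omega$ of generalized quaternion subgroups of the same order with the following properties. Here $K,J\in\Omega$, and $z(K)$ is the involution in $K$.
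\begin{itemize}
\item[(Q1)] If $K\ne J$, then $|K\cap J|\le2$.
\item[(Q2)] If $v\in J\smallsetminus Z(J)$, each conjugate of $v$ in $C_S(z(K))$ normalizes $K$.
\item[(Q3)] If $z=z(K)=z(J)$ and $v\in K$, each $C_\F(z)$-conjugate of $v$ lies in $J$ or centralizes $J$.
\end{itemize}
We need the main theorem of \cite{A2} only in the following range, where its small exceptions do not occur.

\begin{thm}[Aschbacher]\label{t:QFP}
A quasisimple fusion system with a quaternion fusion packet whose members have order at least $2^9$ is the $2$-fusion system of a quasisimple group of Lie type in odd characteristic.
\end{thm}

The next two lemmas are our means of using simplicity.

\begin{lemma}\label{l:closed}
Assume $\F$ is simple and $S$ is nonabelian. If $T\ne1$ is strongly closed and $\Aut_\F(T)$ is a $2$-group, then $T=S$.
\end{lemma}

\begin{proof}
We have $\Out_\F(T)=\Out_S(T)$. By (F2), conjugate elements of $S$ have the same image in the abelianization of this group. Since $S$ is the focal subgroup of $\F$, it follows that $\Out_S(T)=1$, so $S=TC_S(T)$. Hence $\Aut_T(P)=\Aut_S(P)$ for all $P\le T$. A subgroup of $T$ which is fully normalized in $\F$ is therefore fully automized and receptive in the full subsystem over $T$. So that subsystem is saturated, and $T=S$ by (F1).
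\end{proof}

If $\D$ is a conjugacy class of involutions, we call two distinct commuting elements of $\D$ \emph{linked} if their product lies in $\D$. Morphisms preserve this relation.

\begin{lemma}\label{l:part}
Let $\D=\D_1\sqcup\dots\sqcup\D_n$ be a conjugacy class of involutions. Let $x_i\in\D_i$ be elements which are permuted by $S$, and set $E=\gen{x_1,\dots,x_n}$. Assume that each conjugate of an element of $E$ centralizes $E$, that $x_i$ is linked to all other elements of $\D_i$, and that elements of different $\D_i$ are never linked. If $\F$ is simple, then $n=1$.
\end{lemma}

\begin{proof}
Let $Q$ be centric and radical, and let $Y$ be generated by the $\Aut_\F(Q)$-conjugates of $E\cap Q$. Then $N_E(Q)$ centralizes $Y$ and $Q/Y$, so $N_E(Q)\le Q$, and hence $E\le Q$. The sets $Q\cap\D_i$ are thus the components of the linking graph on $Q\cap\D$, and $\Aut_\F(Q)$ permutes them.

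By Alperin's theorem, for each morphism $\varphi$ on a subgroup $P$ there is a permutation $\pi$ with $\varphi(P\cap\D_i)\subseteq\D_{\pi(i)}$ for all $i$. Let $\Delta$ consist of the centric subgroups which meet every $\D_i$. For $P\in\Delta$ the permutation is unique, so we get a homomorphism from the locality in (F4) to $\Sigma_n$. Its kernel contains $E$, and hence is everything. So all morphisms preserve each $\D_i$, and $n=1$.
\end{proof}

If $Q$ is essential, let $H_Q\le\Aut_\F(Q)$ be generated by the automorphisms which extend to morphisms on larger subgroups. Then $H_Q/\Inn(Q)$ is strongly embedded in $\Out_\F(Q)$ and contains $\Out_S(Q)$ \cite[Proposition I.3.3]{AKO}.

\begin{defn}
A \emph{twist} is a triple $(Q,a,\gamma)$, where $Q$ is essential, $a\in N_S(Q)\smallsetminus Q$, $a^2\in Q$, and $\gamma\in\Aut_\F(Q)\smallsetminus H_Q$ has odd order and is inverted by $c_a$ modulo $\Inn(Q)$.
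\end{defn}

We write abelian subgroups additively when convenient. Thus $2M$ is the group of squares in $M$, and $\Omega_k(M)$ is the subgroup killed by $2^k$.

\begin{lemma}\label{l:twist}
\textup{(a)} Choose representatives $Q$ for the classes of essential subgroups. For some of them, choose $a_Q\in N_S(Q)\smallsetminus Q$ with $a_Q^2\in Q$. Then $\F$ is generated by $\Aut_\F(S)$, the twists $(Q,a_Q,\gamma)$, and the groups $\Aut_\F(Q)$ for the remaining $Q$.

\textup{(b)} Let $(Q,a,\gamma)$ be a twist, where $a$ lies in an abelian subgroup $M\trianglelefteq S$. Set
\[ M_0=M\cap Q,\qquad X=\gamma(M_0),\qquad U=M_0X,\qquad Z=M_0\cap X. \]
Then $\gamma$ acts trivially on $Q/U$ and on $Z$, the group $U/Z$ is nontrivial and elementary abelian, and $M_0=[a,X]Z$. In particular, $\gamma$ and $U$ centralize $2M_0$.
\end{lemma}

\begin{proof}
(a) Work in $\Out_\F(Q)$, and write $\bar a$ for the class of $c_{a_Q}$. If $\alpha\notin H_Q$, then $\bar a\cdot{}^\alpha\bar a$ has odd order. So ${}^\alpha\bar a={}^\gamma\bar a$ for some $\gamma$ of odd order inverted by $\bar a$, and $\alpha\in\gamma H_Q$. Now use Alperin's theorem and downward induction on the order of the source of a morphism.

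(b) The subgroups $M_0$ and $X$ are normal in $Q$, and $U/Z=M_0/Z\times X/Z$. Both $c_a$ and ${}^\gamma c_a$ act trivially on $Q/U$ and on $Z$. They act on $U/Z$ quadratically and with order at most $2$, so they also centralize $2(U/Z)$. Hence $\gamma^2$ acts on these three groups as an element of $Q$ does, and so $\gamma$ acts trivially. Thus $2(M_0/Z)=2(X/Z)$, and both are trivial. Also $U\ne Z$ since $\gamma\ne1$.

Set $M_1=[a,X]Z$, a normal subgroup of $Q$. In the same way, $\gamma$ acts trivially on $U/M_1\gamma(M_1)$. It also sends the first direct factor of this group to the second, so $M_1=M_0$.
\end{proof}

\section{Tori and roots}

We treat both cases of Theorem \ref{ThA} by weakening the notion of a weakly closed abelian subgroup.

\begin{defn}
A \emph{torus} of $\F$ is a subgroup $A$ of an abelian group $\Ah\trianglelefteq S$ such that every morphism on $\Ah$ sends $A$ to itself. We set $W=\Aut_\F(A)$. An element or subgroup is \emph{toral} if it is conjugate into $A$.
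\end{defn}

For a $2$-group $P$, consider the normal abelian subgroups on which no element of $P$ acts nontrivially and quadratically. Any two of them commute, so there is a largest one, $D(P)$. It contains $Z(P)$, and $D(P)\le P_0\le P$ implies $D(P)\le D(P_0)$.

\begin{prop}\label{p:GS}
The subgroup $2D(S)$ is a torus of $\F$, with $\Ah=D(S)$.
\end{prop}

\begin{proof}
Set $D=D(S)$ and $A=2D$. Let $Q\ge D$ be fully normalized, and set $T=N_S(Q)$. We claim that if $\Aut_\F(D(T))$ preserves $A$, then so does $\Aut_\F(Q)$.

If not, choose $P$ maximal such that $Q\le P\trianglelefteq T$ and some automorphism of $P$ in $N_\F(Q)$ moves $A$. Set $Y=D(P)\ge D$. By the Frattini argument and the extension axiom, the automizer of $P$ in $N_\F(Q)$ is generated by elements which centralize $2Y$ and elements which extend to $PC_T(2Y)$. Hence $C_T(2Y)\le P$. Suppose an element of $T$ acts nontrivially and quadratically on $Y$. Then some power of it acts as a quadratic involution, so it centralizes $2Y$ and lies in $P$. This is impossible, and so $Y\le D(T)$. Now $D(T)\le C_T(Y)\le P$, whence $D(T)=Y$ is characteristic in $P$. This contradiction proves the claim.

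Each class of subgroups contains a \emph{well placed} member $Q$: one such that $Q_0=Q$ and all $Q_{i+1}=D(N_S(Q_i))$ are fully normalized \cite[\S5]{KL}. We have $Q_i=D$ for large $i$. So by the claim, $\Aut_\F(Q)$ preserves $A$ if $Q$ is well placed and contains $D$.

By Lemma \ref{l:twist}(a), it remains to consider a twist $(Q,a,\gamma)$ with $a\in D$, where $Q$ contains an abelian subgroup $D_1$ with $2D_1=A$. Use the notation of Lemma \ref{l:twist}(b) with $M=D$. Each $x\in D_1$ acts on $D$ with $(x-1)^2=2(1-x)=0$, and hence trivially. So $x$ and $\gamma^{-1}(x)\in xU$ centralize $M_0/Z$, and therefore $x$ centralizes $U/Z$. Thus $\gamma(x^2)\equiv x^2\pmod Z$, which forces $x^2\in Z$. So $\gamma$ centralizes $A$.
\end{proof}

From now on we fix a torus $A\le\Ah$. The centralizer of any subgroup of $A$ contains $\Ah$, so the extension axiom gives the following.
\begin{itemize}
\item If $X$ is toral, some morphism on $N_S(X)$ sends $X$ to a fully normalized subgroup of $A$.
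\item Each morphism between subgroups of $A$ extends to an element of $W$.
\item If $X\le A$ is fully centralized, then $A$ is a torus of $C_\F(X)$ with automizer $C_W(X)$, and $Y\le C_S(X)$ is toral there if and only if $XY$ is toral in $\F$. Also, $A/X$ is a torus of $C_\F(X)/X$. If $X$ is fully normalized, $A$ is a torus of $N_\F(X)$.
\end{itemize}
By Lemma \ref{l:twist}(a), $\F$ is generated by automorphisms of subgroups containing $\Ah$, together with twists $(Q,a,\gamma)$ with $a\in\Ah$. Given a chain of $S$-invariant subgroups of $\Ah$, we can require that $a$ lie in the smallest member not contained in $Q$. We call these the \emph{generators} of $\F$.

\begin{defn}
Let $t\in S$ and $Z\le A$ be such that $Z\gen{t}$ is toral, $t^2\in Z$, $A/Z$ is cyclic of order at least $4$, and $[A,t]+Z$ has index $2$ in $A$. A \emph{root} is a $W$-conjugate $(s,Z_s)$ of such a pair $(c_t|_A,Z)$. We usually denote it by $s$. Set $\lambda_s=1-s\in\End(A)$. The \emph{coroot} of $s$ is the cyclic group $H_s=\lambda_s(A)$, and $z_s$ is its involution.
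\end{defn}

The involution $s$ centralizes $Z_s$ and inverts $H_s$, so there are two cases.
\begin{itemize}
\item The root is \emph{dihedral} if $z_s\notin Z_s$. Then $|A/Z_s|=2|H_s|$, and $C_A(s)=Z_s\oplus\gen{z_s}$ contains $\Omega_1(A)$.
\item The root is \emph{quaternion} if $z_s\in Z_s$. Then $C_A(s)=Z_s$.
\end{itemize}
After multiplying $t$ by an element of $Z$, we can assume that some morphism $Z\gen{t}\to A$ fixes $Z$ pointwise and sends $t$ into $[A,t]$. We then call $t$ a \emph{root element}. It has order $2$ in the dihedral case and $4$ in the quaternion case, and all elements of $t[A,t]$ are $A$-conjugate to it.

If $X\le A$ is fully centralized, the roots of $C_\F(X)$ are the roots $s$ with $X\le Z_s$. The roots of $C_\F(X)/X$ are their images.

\begin{lemma}\label{l:root}
Let $(Q,a,\gamma)$ be a twist with $a\in A$. Set $A_0=A\cap Q$, $X=\gamma(A_0)$ and $Z=A_0\cap X$. If $|X/Z|=2$ and $A/Z$ is not elementary abelian, then $X$ contains a root element for a root $(s,Z)$.
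\end{lemma}

\begin{proof}
Let $N/Z=C_{A/Z}(X)$. If $N\not\le Q$, choose $n\in N_N(Q)\smallsetminus Q$. Then $c_n$ and ${}^\gamma c_n$ stabilize the chain $Q\ge A_0X\ge Z\ge1$, so they generate a $2$-group. This contradicts strong embedding, since $\gamma\notin H_Q$. So $N=A_0$ and $|C_{A/Z}(X)|=2$. Hence $AX/Z$ is dihedral or semidihedral, and $A/Z$ is its cyclic subgroup of index $2$.
\end{proof}

The following proposition is the key step. It says that roots account for the action of all toral elements on $4A$, however complicated the fusion in sections of exponent $2$ or $4$ may be.

\begin{prop}\label{p:key}
Let $W_1\trianglelefteq W$ contain $C_W(4A)$ and all roots. Then each toral element acts on $A$ as an element of $W_1$.
\end{prop}

\begin{proof}
Let $S_1\le S$ be the preimage of $W_1$, and take generators for the chain $2A\le A\le\Ah$. Membership in $S_1$ is preserved by morphisms whose source contains $\Ah$. By Lemma \ref{l:twist}(b), it is preserved by twists with $A\le Q$, and by twists with $a\in A$ and $\gamma(A\cap Q)\le S_1$. In particular,
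\begin{equation}\label{e:sc}
\text{if $S_1$ contains all toral elements, then it is strongly closed.}
\end{equation}

Suppose the proposition fails. Choose $Z\le A$ of maximal order such that some toral subgroup containing $Z$ is not contained in $S_1$. We can assume that $Z$ is fully centralized, and replace $\F$ by $C_\F(Z)$. Since $S_1$ is not strongly closed, there is a generator $(Q,a,\gamma)$ with $a\in A$ and $X=\gamma(A_0)\not\le S_1$, where $A_0=A\cap Q$. By maximality, $A_0\cap X=Z$. Since $X$ centralizes $2A_0$ but not $4A$, we have $2A\not\le Q$. So $a=2a'$ for some $a'\in A$. By Lemma \ref{l:root}, $|X/Z|\ge4$.

Let $Y>Z$ be toral. Call $g\in N_S(Y)$ \emph{$Y$-small} if $\psi(g)\in S_1$ for a morphism $\psi$ on $Y\gen{g}$ with $\psi(Y)\le A$. This does not depend on $\psi$. Indeed, two choices can be composed with morphisms defined on $\Ah$ so as to send $Y$ to the same fully normalized subgroup $Y^*\le A$, and \eqref{e:sc} applies to $N_\F(Y^*)$ by the maximality of $Z$. The $Y$-small elements form a normal subgroup of $N_S(Y)$, which contains every toral subgroup containing $Y$.

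Fix $t\in X\smallsetminus Z$, and choose $x\in X$ such that $F=Z\gen{t,x}$ has $|F/Z|=4$. The elements $t$ and $x$ act on $A$ as commuting involutions or trivially. For $u\in\{x,xt\}$, set
\[ y_u=(1-t)(1+u)a'\in A. \]
This is the commutator of $t$ with an element of $C_A(u)$, so it is $Z\gen{u}$-small. It is fixed by $u$ and inverted by $t$, and $2y_u\in(1+u)A_0\le Z$. So $y_u$ normalizes $F$, and is therefore $F$-small. Hence
\[ y_x+y_{xt}=(1-t)a=[a,t] \]
is $F$-small. Taking $\psi=\gamma^{-1}$, we get $\gamma^{-1}([a,t])\in S_1$.

Since $A_0=[a,X]Z$, this shows that $\gamma^{-1}(A_0)\le S_1$. But then $X=c_a\gamma^{-1}(A_0)\le S_1$, a contradiction.
\end{proof}

\begin{cor}\label{c:exist}
If $\F$ is simple and $A$ has exponent at least $2^{16}$, then some coroot has order at least $2^{15}$.
\end{cor}

\begin{proof}
Otherwise all roots centralize $B=2^{14}A$, and hence so do all toral elements. By Lemma \ref{l:twist}(b), no twist has $a\in B$. So every essential subgroup contains $B$, and all generators preserve $2B\ne0$. Thus $2B$ is normal in $\F$, which is impossible.
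\end{proof}

\begin{lemma}\label{l:cyclic}
Let $M\le A$ be cyclic, $W$-invariant, and of order at least $8$. Then either $\Omega_2(M)$ is weakly closed, or some quaternion root has coroot containing $2M$.
\end{lemma}

\begin{proof}
Generators whose source contains $M$ preserve $2M\ge\Omega_2(M)$. So assume there is a twist with $a\in M$ and $\Omega_2(M)\le Q$. In the notation of Lemma \ref{l:root}, $A_0=[a,X]Z\le M+Z$. Hence $|A_0/Z|=2$, and $(M+Z)/Z$ is cyclic of order at least $4$. We get a root $s$ which acts on $A/Z$, and hence on $M$, by a unit congruent to $-1$ modulo $4$. So $H_s\ge2M$, and $z_s\in2A_0\le Z$.
\end{proof}

\section{Dihedral subgroups}

We first give a criterion, not involving the torus, for a class of involutions to generate a product of dihedral groups.

\begin{lemma}\label{l:dih}
Let $\T\subseteq S$ be a set of involutions, closed under conjugation by $\gen{\T}$. Let $b$ have order $4$, and set $x=b^2$. Assume that $u,ub\in\T$ for some $u$, that no element of $\T$ centralizes $b$, and that distinct commuting elements of $\T$ have product $x$. Then $\gen{\T}$ is dihedral, and $\T$ is its set of noncentral involutions.
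\end{lemma}

\begin{proof}
Choose $u,u'\in\T$ with $M=\gen{u,u'}$ maximal subject to containing $b$. Its noncentral involutions lie in $\T$. Set $g=uu'$. If $\T\not\subseteq M$, then by the growth of normalizers in $2$-groups, some $t\in\T\smallsetminus M$ normalizes $M$. It inverts $b$, so $tgt\in\{g^{-1},g^{-1}x\}$.

Write $tut=ug^k$. If $k$ is odd, then $\gen{u,t}>M$, contradicting maximality. If $k$ is even, then $t$ sends $v=ug^{k/2}$ to $v$ or $vx$. So $t$ commutes with $v$ or $vb$, and $t\in M$. This is again a contradiction.
\end{proof}

\begin{defn}
Let $B_1,\dots,B_n$ be a conjugacy class of cyclic subgroups of order $4$, with involutions $x_i$. Set $E=\gen{x_1,\dots,x_n}$, and let $\D$ be the class of $x_1$. We call the $B_i$ a \emph{frame} if
\begin{itemize}
\item[(i)] they generate their direct product, and each conjugate of an element of $E$ centralizes $E$;
\item[(ii)] each element of $\D$ inverts at most one $B_i$; and
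\item[(iii)] for some $i$, there is $u$ which inverts $B_i$ and satisfies $uB_i\subseteq\D$.
\end{itemize}
In this case, let $\D_i$ consist of $x_i$ and the elements of $\D$ which invert $B_i$, and set $K_i=\gen{\D_i}$.
\end{defn}

Conditions (i) and (ii) are automatic when $n=1$.

\begin{prop}\label{p:frame}
The following hold for any frame.
\begin{enumerate}
\item The $K_i$ form a conjugacy class of dihedral subgroups, $B_i\le K_i$, and $\D_i$ is the set of involutions in $K_i$.
\item If $y\in\D_i$ and $y'\in\D_j$ with $i\ne j$, then $\gen{y,y'}$ is conjugate into $E$.
\item Each conjugate of an element of $K_1$ lies in some $K_i$, and each four-subgroup of $K_i$ has automizer $\Sigma_3$.
\item If $\F$ is simple, then it is the fusion system of $PSL_2(q)$ for some odd $q$.
\end{enumerate}
\end{prop}

\begin{proof}
Since $B_1\le C_S(x_1)$, some $x_i$ is fully centralized; say $x_1$. If $y\in\D$ centralizes all $B_i$, a morphism on $C_S(y)$ sending $y$ to $x_1$ permutes the $B_i$, so $y$ is some $x_i$. Hence the $\D_i$ partition $\D$. Applied to $y=x_i$, the same argument shows that $\Aut_\F(C_S(E))$ permutes the $\D_i$ transitively.

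\smallskip\noindent\textbf{(a,b) }
Conjugation by $B_i$ shows that $x_i$ is linked to all other elements of $\D_i$. Let $y\in\D_i$ and $y'\in\D_j$ commute, where $i\ne j$. If neither is in $E$, then $yy'$ inverts both $B_i$ and $B_j$. If $y=x_i$, a morphism on $C_S(y')$ sending $y'$ to $x_1$ sends $y$ to another $x_k$. In both cases $yy'\notin\D$. So the $\D_i$ are the components of the linking graph.

Let $t,t'\in\D_i\smallsetminus\{x_i\}$ be distinct and commute. A morphism on $\gen{x_i,t,t'}$ sending $t$ to $x_1$ sends all three generators into $\D_1$. So $t$ and $t'$ are linked. Thus $tt'$ lies in $\D_i$ and centralizes $B_i$, whence $tt'=x_i$. Now (a) follows from Lemma \ref{l:dih}.

The groups $K_i$ normalize each other and have distinct centers, so they commute. To get (b), first move $y$ to $x_1$, and then move the image of $y'$ as above.

\smallskip\noindent\textbf{(c) }
We claim that $K_1$ is normal in $C_\F(x_1)$. It is weakly closed there, so it suffices to show that each essential subgroup $Q$ of $C_\F(x_1)$ contains it. If not, choose $u\in N_{K_1}(Q)\smallsetminus Q$. Let $Y$ be the intersection of $Q$ with the cyclic subgroup of index $2$ in $K_1$. Then $[Q,u]\le Y\trianglelefteq Q$ and $x_1\in Y$.

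By the Baer--Suzuki theorem, there is an automorphism $\alpha$ of $Q$ in $C_\F(x_1)$ such that $\gen{c_u,{}^\alpha c_u}$ contains an element $\gamma\ne1$ of odd order. It acts trivially on $Q/Y\alpha(Y)$, and so nontrivially on the metacyclic group $Y\alpha(Y)$. Hence $|Y|\ge4$, so $B_1\le Y$, and $\gamma$ centralizes $B_1$. But a metacyclic $2$-group with a nontrivial automorphism of odd order is homocyclic or $Q_8$ \cite[\S3]{CG}, and the fixed subgroup then has order at most $2$. This proves the claim.

If $v\in K_1$ has order at least $4$, any morphism on $\gen{v}$ sends $B_1$ to some $B_i$. By the claim, it sends $v$ into $K_i$. Conjugates of involutions in $K_1$ lie in $\D$. Finally, $B_i$ induces on a four-group $\gen{x_i,y}\le K_i$ the transposition fixing $x_i$, and moving $y$ to $x_1$ gives the one fixing $y$.

\smallskip\noindent\textbf{(d) }
Lemma \ref{l:part} gives $n=1$, and then $S=K_1$ by (c) and Lemma \ref{l:closed}. So $S$ is dihedral with one class of involutions.
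\end{proof}

We now return to the torus. A dihedral root with coroot $H$ is \emph{pure} if no quaternion root has coroot containing $32H$.

\begin{prop}\label{p:orth}
Let $s$ be a pure dihedral root with $|H_s|\ge2^7$. Let $H_1,\dots,H_n$ be the distinct $W$-conjugates of $H_s$, and set $B_i=\Omega_2(H_i)$.
\begin{enumerate}
\item The sum of the $H_i$ is direct, and a conjugate of $s$ with coroot $H_i$ centralizes $H_j$ for $j\ne i$.
\item The $B_i$ form a conjugacy class in $\F$.
\item If every root normalizes every $H_i$, then the $B_i$ form a frame.
\end{enumerate}
\end{prop}

\begin{proof}
Write $H=H_s$, $Z=Z_s$ and $x=z_s$. If $s'$ is conjugate to $s$, then $H_i\le H_{s'}+Z_{s'}$ by comparing orders, so $\lambda_{s'}(H_i)\le2H_{s'}$. Thus the conjugates of $s$ act trivially on $A/\sum H_i$ and on the Frattini quotient of $\sum H_i$. They therefore generate a normal $2$-subgroup of $W$, which lies in $\Aut_S(A)$. By the extension axiom, each of them has a root element. Let $t$ be one for $s$.

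\smallskip\noindent\textbf{Step 1. }
Let $Z_0\le Z$ be fully centralized, with $Z/Z_0$ cyclic of order at most $4$. We show that $16H$ is $C_W(Z_0)$-invariant.

The group $M=4(A/Z_0)$ is cyclic of order at least $2^6$. Its involution is the image $\bar x$ of $x$, and $[M,t]=2M$. Since $A/Z_0$ has rank at most $2$, it follows that $C_W(Z_0)$ is a $2$-group, and so is induced by $C_S(Z_0)$.

Apply Lemma \ref{l:cyclic} to $M$ in $\mathcal{G}=C_\F(Z_0)/Z_0$. If $\Omega_2(M)$ is weakly closed, it is a frame, and we set $Y=Z_0$ and $u=t$. Otherwise, let $u$ lift a quaternion root element of $\mathcal{G}$ whose coroot contains $2M$, and set $Y=Z_0+\gen{x}$. An element which inverts $2M/\gen{\bar x}$ cannot centralize $\Omega_2(M)$. So by Lemma \ref{l:cyclic} again, $\Omega_2(M/\gen{\bar x})$ is a frame in $C_{\mathcal{G}}(\bar x)/\gen{\bar x}$.

In both cases, Proposition \ref{p:frame} gives $K\trianglelefteq C_S(Z_0)$ with $u\in K$ and $K/Y$ dihedral. It is generated by toral subgroups containing $Y$, so $Y\le Z(K)$ and $[K,K]$ is cyclic. Hence $N=A\cap[K,K]$ is cyclic and normal in $C_S(Z_0)$. It contains $[A,u,u]$, so $N+Z_0\ge16A$. Thus $16H\le\lambda_s(N)\le N$, and the assertion follows.

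\smallskip\noindent\textbf{Step 2. }
Let $\T$ be the set of root elements for the conjugates $s'$ of $s$ with $z_{s'}=x$. We show that distinct commuting elements of $\T$ have product $x$. It suffices to treat $t$ and an element $t'$ with root $s'$.

Since $s$ and $s'$ commute, $s'$ normalizes $H$. The group $H$ embeds in $A/Z_{s'}$ with the same image as $H_{s'}$, so $s'$ inverts $H$. Likewise $s$ inverts $H_{s'}$. Hence $\lambda_{s'}(Z)\le C_{H_{s'}}(s)=\gen{x}$. So $Z/Z_0$ is cyclic of order at most $4$, where $Z_0=Z\cap Z_{s'}$.

After applying a morphism on $C_S(Z_0)$, we can assume $Z_0$ is fully centralized. By Step 1, Lemma \ref{l:cyclic} and purity, $\Omega_2(H)$ is weakly closed in $C_\F(Z_0)$. It is thus a frame there. Both $t$ and $t'$ are conjugate to $x$ in $C_\F(Z_0)$, so $tt'=x$ by Proposition \ref{p:frame}(a).

\smallskip\noindent\textbf{Step 3. }
No element of $\T$ centralizes $\Omega_2(H)$, since $x$ is not a square in $Z_{s'}\oplus\gen{x}$. So $\gen{\T}$ is dihedral by Lemma \ref{l:dih}. It contains each $H_i$ which contains $x$, and so there is only one such $H_i$.

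The $H_i$ therefore have distinct involutions $x_i$. A conjugate $s'$ of $s$ with coroot $H_i$ centralizes $\Omega_1(A)$, so it normalizes each $H_j$. For $j\ne i$ we get $\lambda_{s'}(H_j)\le H_i\cap H_j=0$, and $x_j\in2C_A(s')\le Z_{s'}$. This proves (a).

A generating twist whose source contains $B_i$ fixes $x_i$. When $x_i$ is fully centralized, $B_i$ is weakly closed in $C_\F(x_i)$ by Lemma \ref{l:cyclic}. Hence for each $i$, such a twist preserves $B_i$. This proves (b).

\smallskip\noindent\textbf{Step 4. }
Assume the hypothesis of (c). By Proposition \ref{p:key}, all toral elements centralize $E=\gen{x_1,\dots,x_n}$. So only condition (ii) needs proof.

Let $v=\sum_{j\in J}x_j$. A root $r$ which inverts some $B_j$ with $j\in J$ has $H_r\ge2H_j$. It is dihedral by purity, and it centralizes the other $H_i$, so $v\notin Z_r$. Apply Proposition \ref{p:key} to the centralizer of a fully centralized conjugate of $v$. We find that if $\gen{v,y}$ is toral, then $y$ centralizes $B_j$ for all $j\in J$.

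Now let $y$ be conjugate to $x_1$, and let $V$ be generated by those $x_i$ such that $y$ inverts $B_i$. Choose a morphism $\varphi$ on $C_S(y)$ with $\varphi(y)=x_k$ for some $k$. If $0\ne v\in V$, then $\gen{v,y}$ is not toral. So $\varphi(v)$ does not centralize $B_k$, since otherwise a morphism on its centralizer would move both it and $B_k$ into $A$, by (b). Thus $V$ embeds in $\Aut(B_k)$, and $|V|\le2$.
\end{proof}

\section{Quaternion roots}

Call a root $s$ \emph{big} if it is quaternion and $|H_s|\ge2^8$. Suppose $z=z_s$ is fully centralized, and set $\bar\C=C_\F(z)/\gen{z}$. The image of $s$ in $\bar\C$ is dihedral. It is also pure, since an element which inverts $\Omega_3(H_s)/\gen{z}$ does not centralize $\Omega_2(H_s)$. So Proposition \ref{p:orth} applies.

\begin{lemma}\label{l:big}
Let $s$ be big, and let $H_1,\dots,H_n$ be the $W$-conjugates of $H_s$ which contain $z_s$.
\begin{enumerate}
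\item The $H_i$ are independent modulo $z_s$, and a conjugate of $s$ with coroot $H_i$ centralizes $2H_j$ for $j\ne i$. Each element of $W$ which fixes $\Omega_2(H_s)$ normalizes $H_s$.
\item Each conjugate of $\Omega_3(H_s)$ lies in $A$. If a toral element $y$ centralizes $\Omega_3(H_s)$, then $\gen{y}\Omega_3(H_s)$ is toral.
\item Two roots $r,r'$ with $H_r=H_{r'}$ and $z_r\ne z_s$ agree on $4H_s$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from Proposition \ref{p:orth}(a). A generating twist whose source contains $\Omega_3(H_s)$ fixes $z_s$, so the first statement of (b) follows from Proposition \ref{p:orth}(b). For the second, move $y$ into $A$ by a morphism on $C_S(y)$.

In (c), $rr'=1+\nu$, where $\nu=\lambda_{r'}-\lambda_r$ and $\nu^2=0$. Then $(rr')^4=1+4\nu$ normalizes $H_s$ by (a), so $4\nu(H_s)\le H_s\cap H_r=0$.
\end{proof}

For $s$ big and $r$ any root, write $s\to r$ if $z_s\in Z_r$ and $r(H_s)\ne H_s$. Call $s$ \emph{isolated} if there is no such $r$.

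\begin{prop}\label{p:packet}
Let $s$ be big and isolated, with $z=z_s$ fully centralized. Then there is a subgroup $K$, containing $H_s$ and a root element for $s$, whose conjugates form a quaternion fusion packet. If $H_s$ is $W$-invariant and $z$ is central in $\F$, then $K$ is generated by the conjugates of $\Omega_2(H_s)$, and supports a normal subsystem isomorphic to that of some $SL_2(q)$.
\end{prop}

\begin{proof}
Use the notation of Lemma \ref{l:big}, with $H_1=H_s$. Proposition \ref{p:orth}(c) gives a frame in $\bar\C$. Let $K_i\ge H_i$ be the preimages of its dihedral groups. Their involutions modulo $z$ lift to elements with square $z$, so the $K_i$ are generalized quaternion. By Proposition \ref{p:frame}(a,b), they commute with each other, and they are the conjugates of $K=K_1$ with involution $z$.

Each conjugate $z'$ of $z$ can be sent to $z$ by a morphism on $C_S(z')$. So (Q1) holds, and (Q3) follows from Proposition \ref{p:frame}(c). For (Q2), let $v\in C_S(z)$ be conjugate to an element of $K$ of order at least $4$. We must show that $v$ normalizes each $H_i$.

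Suppose $|v|=4$. Choose a morphism $\varphi$ on $C_S(v)$ with $\varphi(\gen{v})=\Omega_2(H')$, where $H'$ is $W$-conjugate to $H_s$. The involution $\varphi(z)$ centralizes $\Omega_2(H')$. So it normalizes $H'$ and centralizes $2H'$. By Lemma \ref{l:big}(b), $\gen{v,z}$ is toral. Hence $v$ normalizes each $H_i$, by Proposition \ref{p:key} applied to $\bar\C$.

Suppose $|v|\ge8$. By Lemma \ref{l:big}(b), the involution $z'$ of $\gen{v}$ lies in $A$. A morphism on $C_S(z')$ sending $z'$ to $z$ preserves $A$, and sends $v$ into the cyclic subgroup of index $2$ in some $K_j$. That subgroup is normalized by $A$, so $v$ acts quadratically on $A$. If $v$ sent a generator $h$ of $H_i$ to $h'\in H_k$ with $k\ne i$, it would send $h'$ to $2h'-h$. This element lies in none of the $H_l$, which is impossible. So (Q2) holds.

Under the last hypothesis, $n=1$ and $K$ is strongly closed. By Proposition \ref{p:frame}(c), $\F$ contains the fusion system $\E$ of $SL_2(q)$ over $K$, for suitable $q$. Each injection between subgroups of $K$ is the composite of a morphism in $\E$ and an automorphism of $K$, and $\Aut(K)$ preserves $\E$. So $\E=O^{2'}(\E)$ is normal by (F1).
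\end{proof}

When there are no isolated roots, the Weyl group of $DI(4)$ appears.

\begin{prop}\label{p:G24}
Assume no big root is isolated, and some quaternion root has coroot of order at least $2^{10}$. Then there are a subgroup $A_1\cong(\Z/16)^3$ of $4A$ and a set $\mathcal{R}$ of conjugate big roots with the following properties.
\begin{enumerate}
\item The roots in $\mathcal{R}$ normalize $A_1$. They generate on it a group $\Gamma_1\cong\{\pm1\}\times GL_3(2)$, which maps onto $GL(V_1)$, where $V_1=\Omega_1(A_1)$. They induce the $21$ \emph{reflections} $-\tau$, where $\tau\in GL_3(2)$ is an involution.
\item They have $21$ coroots, one for each reflection, and these are permuted by $N_W(A_1)$. For $\sigma\in\mathcal{R}$, $[A_1,\sigma]=\Omega_4(H_\sigma)$ and $C_{A_1}(\sigma)\cong(\Z/16)^2$. Each involution in $V_1$ lies in three of the coroots, and their sum contains $A_1$.
\item Each toral element normalizes $A_1$ and acts on it as an element of $\Gamma_1$. The sum of the distinct $W$-conjugates $A_1,\dots,A_n$ is direct, and $\mathcal{R}$ centralizes $A_j$ for $j\ne1$.
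\end{enumerate}
\end{prop}

\begin{proof}
For a root $r$, define a linear form $f_r$ on $\Omega_1(A)$ by $\lambda_r(v)=f_r(v)z_r$. Suppose $s\to r$. If $h$ generates $H_s$ and $b$ generates $\Omega_2(H_s)$, then $H_r$ contains $h-r(h)$. So Lemma \ref{l:big}(a) gives
\begin{equation}\label{e:arrow}
|H_r|\ge\tfrac12|H_s|,\qquad z_r=b-r(b),\qquad f_s(z_r)=1,\qquad f_r(z_s)=0.
\end{equation}
Also $r$ is quaternion, since it moves an involution in $A/\gen{z_s}$.

By hypothesis there is thus a chain $s\to r\to p$ of big roots. Set $s'=rsr$. Then $s'\to r$ and $f_{s'}=f_s+f_r$. Since $f_r(z_p)=1$, we can interchange $s$ and $s'$ if necessary, and assume $f_s(z_p)=0$ and $f_{s'}(z_p)=1$.

We claim that $f_p(z_s)=1$. Assume not, so that $z_s\in Z_p$. By \eqref{e:arrow}, $p$ normalizes $H_s$. Since $p$ fixes $z_r=b-r(b)$, it also normalizes $H_{s'}$. It then centralizes $H_{s'}$, because $z_p\ne z_s$. So $\lambda_{ps'p}=-\lambda_{s'}$ on $H_p$. By Lemma \ref{l:big}(c), these two maps also agree on $\Omega_2(H_p)$. Hence $f_{s'}(z_p)=0$, a contradiction.

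Thus $(f_p,f_s,f_r)$ is dual to $(z_s,z_r,z_p)$. Set $A_1=\Omega_4(H_s\oplus H_r\oplus H_p)$. The group $\gen{s,r,p}$ preserves $H_s\oplus H_r\oplus H_p$, and its generators act on $V_1$ as elementary matrices which generate $GL(V_1)$. Let $\mathcal{R}$ be the orbit of $s$ under this group. It induces all $21$ transvections of $V_1$, and the formulas for $[A_1,\sigma]$ and $C_{A_1}(\sigma)$ follow.

The group $A_1$ is generated by the subgroups $\Omega_4(H_\sigma)$ for any three $\sigma\in\mathcal{R}$ with independent involutions. So by Lemma \ref{l:big}(c), two roots with the same coroot agree on $A_1$. By Lemma \ref{l:big}(a), at most three conjugates $H$ of $H_s$ with $\Omega_2(H)\le A_1$ contain a given involution. Hence there are exactly three, one for each transvection with that center. Their sum has three invariants, each at least $16$, and so contains $A_1$. This proves (b).

An element of $N_W(A_1)$ which centralizes $V_1$ preserves all $21$ coroots, and hence acts on $A_1$ as a scalar. The elements of $\mathcal{R}$ have determinant $-1$ on $A_1$. So the scalars in $\Gamma_1$ are $\pm1$, and (a) follows.

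Now let $\rho$ be any root. Choose $0\ne v\in V_1\cap Z_\rho$, and let $\sigma_1,\sigma_2,\sigma_3\in\mathcal{R}$ have the three coroots containing $v$. The forms $f_\sigma$ for $\sigma\in\mathcal{R}$ lie in the span of $f_s,f_r,f_p$, which restricts isomorphically to $V_1^*$. Hence $f_{\sigma_1}+f_{\sigma_2}+f_{\sigma_3}=0$ on all of $\Omega_1(A)$. If $\rho$ moved one of the three coroots to a fourth, this sum would take the value $1$ on $z_\rho$, by \eqref{e:arrow} and Lemma \ref{l:big}(a).

So $\rho$ permutes the three coroots, and normalizes $A_1$. It acts on $A_1$ as a scalar, or as a scalar times a reflection. Since $[A_1,\rho]$ is cyclic, the scalar is $1$. Proposition \ref{p:key} now gives the first statement of (c).

If $\sigma\in\mathcal{R}$ acts nontrivially on $A_j$, then $\Omega_4(H_\sigma)\le A_j$. Since $A_j$ is invariant under all roots, $A_j=A_1$. The sum is direct because $\Gamma_1$ fixes no involution in $V_1$.
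\end{proof}

\section{The Benson--Solomon systems}

We recall the structure of a Sylow $2$-subgroup $T$ of $G=\Spin_7(q)$; see \cite{LO,AC}. By \cite[Theorem A(c)]{BMO}, we can take $q\equiv1\pmod4$. We only need the case $2^6\mid q-1$. Set $\LL=\F_T(G)$ and $\gen{z}=Z(G)=Z(T)$.
\begin{itemize}
\item All involutions other than $z$ are $G$-conjugate, and $T$ has a normal four-subgroup $U=\{1,z_1,z_2,z_3=z\}$.
\item $C_G(U)$ contains a central product of three copies of $SL_2(q)$, with centers $\gen{z_k}$ and Sylow subgroups $K_k=\gen{g_k,t_k}$, where $\gen{g_k}$ has index $2$. We have $C_T(U)=K_1K_2K_3\gen{d}$, where $d$ is a product of square roots of the $g_k$ in the algebraic group. It interchanges the two classes of subgroups $Q_8$ in each $K_k$.
\item $R=\gen{g_1,g_2,g_3,d}$ is homocyclic of rank $3$ and index $16$ in $T$, and $R=C_T(\Omega_2(R))$. The group $\Aut_\LL(R)=W(B_3)$ acts on $\Omega_1(R)$ as the stabilizer of $z$, with kernel $\pm1$.
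\end{itemize}
Any subgroup isomorphic to $R$ contains $16R$, and so equals $R$. An automorphism of $T$ of odd order preserves the unique $T$-invariant flag in $\Omega_1(R)$, so it centralizes $R$, and hence $T$. Thus $\Aut(T)$ is a $2$-group.

Levi and Oliver \cite{LO} construct $\F_\Sol(q)$ as a saturated system over $T$ with one class of involutions and with $\LL$ as the centralizer of $z$. We need to know that these properties characterize it. Closely related statements are in \cite{LO,AC}; we include a proof.

\begin{lemma}\label{l:unique}
Any two saturated systems $\F$ and $\F'$ over $T$, each with one class of involutions and with centralizer of $z$ equal to $\LL$, are isomorphic.
\end{lemma}

\begin{proof}
Set $V=\Omega_1(R)$ and $P=C_T(U)$. A morphism on $P$ sending $z_1$ to $z$ preserves $R$. So $\Aut_\F(R)$ maps onto $GL(V)$ with kernel $\pm1$, and the determinant splits this extension. The same holds for $\F'$.

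The module $\End(V)$ is the sum of the trivial and Steinberg modules, so $H^1(GL(V);\End(V))=0$. Hence $\Aut_\F(R)$ and $\Aut_{\F'}(R)$ are conjugate by an automorphism of $R$ which is trivial on $V$. This automorphism centralizes $W(B_3)$. It is therefore a scalar, since $\End_{W(B_3)}(V)=\mathbb{F}_2$. Thus $\Aut_\F(R)=\Aut_{\F'}(R)$.

Both $\Out_\F(P)$ and $\Out_{\F'}(P)$ map isomorphically to $\Aut(U)\cong\Sigma_3$, because an automorphism of odd order which centralizes $U$ centralizes $V$, $R$ and $P$. Using $\LL$ and $\Aut_\F(P)$, any involution can be moved to $z$ by a morphism on its centralizer. So by Alperin's theorem, they generate $\F$. The same holds for $\F'$.

Consider the automorphisms of $P$ which centralize $R$ and send each $t_k$ to some $g_k^{e_k}t_k$. The parities of the $e_k$ embed their image $\Delta\le\Out(P)$ in $\mathbb{F}_2^3/\gen{(1,1,1)}$. Conjugation by a square root of $g_3$ is a diagonal automorphism $\eta$ of $G$ which normalizes $T$, and has class $(0,0,1)$. Hence $\Delta\cdot\Out_\F(P)\cong\Sigma_4$.

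Both automizers of $P$ permute the $K_k$, since they preserve $C_\LL(U)$. By the extension axiom they have the same restrictions to $R$. So $\Out_{\F'}(P)$ lies in this copy of $\Sigma_4$. The transposition generating $\Out_T(P)$ lies in exactly two subgroups $\Sigma_3$, and $\eta$ interchanges them. Thus $\F'=\F$ or $\F'={}^\eta\F$.
\end{proof}

\begin{prop}\label{p:Sol}
If $\F$ is simple and satisfies the hypotheses of Proposition \ref{p:G24}, then $\F\cong\F_\Sol(q)$ for some $q$.
\end{prop}

\begin{proof}
Set $V_i=\Omega_1(A_i)$. The kernel of the action of $W$ on $\{A_1,\dots,A_n\}$ maps onto each $GL(V_i)$. So $N_S(A_i)$ acts on $V_i$ as a Sylow $2$-subgroup, and fixes a unique flag $\gen{x_i}<U_i<V_i$. Number the $A_i$ so that $|N_S(A_1)|$ is maximal. Then $z=x_1$ and $U=U_1=\{1,z_1,z_2,z_3=z\}$ are fully centralized, and $z_1$ is fully centralized in $\C=C_\F(z)$. Let $\D$ be the class of $z$.

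\smallskip\noindent\textbf{Step 1: a component of $\C$. }
Let $\sigma_k\in\mathcal{R}$ induce the transvection of $V_1$ with axis $U$ and center $z_k$. Its coroot is $C_W(U)$-invariant. By Proposition \ref{p:packet}, it lies in a quaternion group $K_k$ supporting a normal subsystem $\E_k$ of $C_\F(U)$ of type $SL_2$. The $K_k$ have the same order, since $\Aut_\F(C_S(U))$ permutes them transitively. The same proposition shows that the $\C$-conjugates of $K_1$ form a packet in $\C$.

By (F3), each $\E_k$ lies in $E(\C)$. Let $T_1,\dots,T_m$ be the Sylow groups of the components of $\C$. Their product is strongly closed in $\C$, so it contains the three coroots through $z$, and hence $A_1$.

Write $K_1=\gen{g,t}$ with $\gen{g}$ of index $2$, and $g=h_1\cdots h_m$ with $h_j\in T_j$. Each $h_j$ centralizes $g$, hence $U$, and so normalizes $K_1$. Thus $[h_j,t]\in\gen{g}\cap T_j$, and the product of these commutators is $g^{\pm2}$. So $g^2$ lies in the Sylow group $T$ of some component $\LL$. Since $T$ is strongly closed in $E(\C)$, we get $K_1\le T$.

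The stabilizer $W(B_3)$ of $z$ in $\Gamma_1$ is generated by nine reflections, the conjugates of $\sigma_1$ and $\sigma_3$. So it lies in the normal subgroup $\Aut_{E(\C)}(A_1)$ of $\Aut_\C(A_1)$, and preserves $T\cap A_1$. If $\sigma$ has center $z$ and moves $z_1$, then $\lambda_\sigma$ maps $\Omega_4(H_{\sigma_1})$ onto $\Omega_4(H_\sigma)$. Hence $T$ contains $\Omega_4(H_\sigma)$ for all nine reflections, and so contains $K_2$ and $K_3$.

By Lemma \ref{l:big}(b), all $\C$-conjugates of $\Omega_3(H_{\sigma_1})$ now lie in $T$. This subgroup is not central in $T$, so $\LL$ is conjugate to no other component. Thus $\LL$ is normal in $\C$. Both $T$ and the product $T'$ of the other $T_j$ are strongly closed in $\C$, and $A_1\le T$.

\smallskip\noindent\textbf{Step 2: identification of $\LL$. }
The $\LL$-conjugates of $K_1$ form a packet in $\LL$. By Theorem \ref{t:QFP}, $\LL=\F_T(G)$ with $G$ quasisimple of Lie type over some $\mathbb{F}_q$, $q$ odd. By the $Z^*$-theorem, $z\in Z(G)$. The $\E_k$ are components of $C_\LL(z_1)$, so $C_G(z_1)$ has three components of type $SL_2$, with Sylow subgroups $K_k$.

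The diagram of an involution centralizer is obtained from the extended Dynkin diagram by deleting one node of mark $2$ or two nodes of mark $1$ (see \cite[\S4.5]{GLS3}). Three factors $A_1$ occur only in types $B_3$ and $D_4$. In type ${}^3D_4$ there are just two components. In type ${}^2D_4$, three components are defined over fields of orders $q,q,q^2$, so their Sylow subgroups have different orders. In untwisted type $D_4$, the center of a root $SL_2$ is not central in $G$, whereas $z\in K_3$. So $G=\Spin_7(q)$, and our notation agrees with that at the start of the section.

\smallskip\noindent\textbf{Step 3: $n=1$. }
Fix $j\ne1$. The roots attached to $A_j$ are roots of $\C$. After conjugating by $C_W(z)$, choose a four-subgroup of $V_j$ which is fully normalized in $\C$. As in Step 1, Proposition \ref{p:packet} and (F3) show that $TT'$ contains a coroot $H$ of one of these roots, and a root element $t$ for it. Both centralize $A_1$, and $C_T(A_1)\le R$ is abelian. So $2H=[H,t]\le T'$. By strong closure, $A_j\le T'$ for every $j\ne1$.

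Let $y\in\D$. We claim:
\begin{itemize}
\item[(1)] For each $i$, there is $0\ne v\in V_i$ such that $\gen{y,v}$ is toral.
\item[(2)] If $v$ is as in (1) and $[A_i,y]\ne1$, then $\gen{y,v}$ is conjugate into $V_i$, and $y$ centralizes $A_j$ for all $j\ne i$.
\end{itemize}
A reflection which fixes an involution $v\in V_i$ centralizes $\Omega_4$ of one of the three coroots through $v$. The negative of a reflection $\sigma$ centralizes $\Omega_4(H_\sigma)$. So (1) follows from Lemma \ref{l:big}(b), unless $y$ inverts $A_i$. In that case, let $\varphi$ be a morphism on $C_S(y)$ with $\varphi(y)=z$. Each subgroup $C_2^3$ of $\Gamma_1$ contains a reflection. So for some $0\ne v\in V_i$, $\varphi(v)$ acts on $A_1$ trivially or as a reflection fixing $z$. Then $\gen{\varphi(v),z}$ is toral, which proves (1).

For (2), we can assume $v=z$. Then $y$ is $\C$-conjugate into some $V_j$, so $y\in T$ if $j=1$, and $y\in T'$ otherwise. The claim follows since $[T,T']=1$.

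Let $\D_i$ consist of the involutions in $V_i$ and the elements of $\D$ which act nontrivially on $A_i$. Suppose $y\in\D$ centralizes all $A_i$. By Lemma \ref{l:big}(b), a morphism on $C_S(y)$ sending $y$ to $z$ permutes the $V_i$, so $y$ lies in one of them. Together with (1) and (2), this shows that the $\D_i$ partition $\D$.

Let $y\in\D_i$ and $y'\in\D_j$ commute, with $i\ne j$. If neither lies in $A$, then $yy'$ acts nontrivially on two factors. If $y\in V_i$, a morphism on $C_S(y')$ sends $y$ and $y'$ into different $V_k$. So they are not linked.

Let $y\in\D_i\smallsetminus V_i$. If $y$ acts on $A_i$ as a reflection, then $\gen{y,x_i}$ is toral, so $y$ is linked to $x_i$ by (2). Otherwise $x_i\in[A_i,y]$, and $yx_i$ is $A$-conjugate to $y$. So Lemma \ref{l:part} applies, and $n=1$.

\smallskip\noindent\textbf{Step 4: $T=S$. }
Now $z\in Z(S)$ and $U\trianglelefteq S$. Set $P=C_S(U)$ and $M=K_1K_2K_3$, so that $(P\cap T)/M=\gen{\bar d}$ has order $2$. The stabilizer of $z$ in $\Aut_\F(P)$ fixes $\bar d$. So the orbit of $\bar d$ consists of central involutions $\bar d_1,\bar d_2,\bar d_3=\bar d$ of $P/M$, not necessarily distinct, which are permuted as the $z_k$ are.

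For $\tau\in T\smallsetminus P$, we have $\bar d_1\bar d_2=[\tau,\bar d_1]\in\gen{\bar d}$. Each $\bar d_k$ interchanges the two classes of subgroups $Q_8$ in $K_1$, so $\bar d_1\bar d_2\ne\bar d$. Hence the $\bar d_k$ are equal, and $\Aut_\F(P)$ preserves $P\cap T$.

Thus $T$ is strongly closed in the system $\F_0$ generated by $\C$ and $\Aut_\F(P)$. Each involution of $T$ can be moved to $z$ by a morphism in $\F_0$ on its centralizer in $S$. Apply such a morphism to the element $v$ in (1). It sends $y$ to an element which is $\C$-conjugate into $V_1$. Hence $\D\subseteq T$.

If $Q$ is centric and $\alpha\in\Aut_\F(Q)$, we can now return $\alpha(z)$ to $z$ by a morphism in $\F_0$ on $Q$. So $\alpha$ lies in $\F_0$. Thus $\F=\F_0$, and $T$ is strongly closed in $\F$. Since $\Aut(T)$ is a $2$-group, $T=S$ by Lemma \ref{l:closed}. The Frattini condition for the normal subsystem $\LL$ gives $\C=\LL$, and Lemma \ref{l:unique} finishes the proof.
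\end{proof}

\section{Simple fusion systems with large tori}

It remains to assemble the pieces.

\begin{proof}[Proof of Theorem \ref{ThA}]
In case (a), the given subgroup is a torus, with $\Ah=A$. In case (b), $D\le D(S)$, and we take the torus of Proposition \ref{p:GS}. In both cases $A$ has exponent at least $2^{16}$. By Corollary \ref{c:exist}, there is a root $s$ with $|H_s|\ge2^{15}$.

Suppose first that no quaternion root has coroot of order at least $2^{10}$. Then $s$ is dihedral and pure. Suppose a root $r$ moves one of the conjugates $H_i$ of $H_s$. By Proposition \ref{p:orth}(a), $|H_r|\ge|H_s|$, and $r$ moves an involution of $A$. So $r$ is quaternion, contrary to our assumption. Hence Proposition \ref{p:orth}(c) gives a frame, and $\F$ is the fusion system of $PSL_2(q)$ by Proposition \ref{p:frame}(d).

Now suppose there is such a quaternion root. If some big root is isolated, then $\F$ has a quaternion fusion packet by Proposition \ref{p:packet}. By Theorem \ref{t:QFP}, it is the fusion system of a quasisimple group of Lie type in odd characteristic. The center of that group has odd order since $\F$ is simple, so we can pass to the simple quotient. If no big root is isolated, then $\F\cong\F_\Sol(q)$ by Proposition \ref{p:Sol}.
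\end{proof}

\begin{proof}[Proof of Corollary \ref{CoB}]
For (a), apply Theorem \ref{ThA}(b) with $D=Z(S)$. The Sylow group of $\F_\Sol(q)$ has center of order $2$, so that case does not occur.

For (b), by \cite[Theorem A(c,d) and Proposition 1.4]{BMO} we can assume $q\equiv1\pmod4$, possibly after changing the twisted type. Then $q-1$ has $2$-part $2^e$ with $e\ge18$. Let $L$ be the cocharacter lattice of a maximal split torus in the simply connected group. By comparing orders, the normalizer of this torus contains a Sylow $2$-subgroup. So the image $D$ of $L/2^eL$ in the simple group can be taken normal in $S$. It has exponent at least $2^{e-1}$, and $S$ acts on it through the relative Weyl group.

If some element of $S$ acted nontrivially and quadratically on $D$, then an involution $w$ in that Weyl group would act quadratically. Then $2(w-1)L$ would map into the center of the simply connected group, where $w$ both fixes and inverts it. So $4(w-1)L\subseteq2^eL$, and $w\equiv1\pmod4$. This is impossible for an involution in $GL(L)$. Hence Theorem \ref{ThA}(b) applies.
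\end{proof}

\end{document}
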